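\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\G}{\Gamma}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Obar}{\overline{\Omega}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\bt}{b^{(2)}}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[]{Convex cocompact groups and the action dimension conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^2$-Betti numbers of a convex cocompact subgroup of ${\rm PGL}(d+1,\R)$ vanish above degree $d/2$.
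This is the action dimension conjecture of Davis and Okun for convex cocompact projective actions.
The same bound is obtained for groups with a projective Anosov representation
and for finitely generated geometrically finite Kleinian groups.
The main step is a vanishing theorem with coefficients in exterior powers
for convex projective manifolds with boundary, which need not be compact.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The $L^2$-Betti numbers $\bt_p(\G)$ of a discrete group $\G$ are expected to restrict the manifolds on which $\G$ can act.
Davis and Okun (\cite{DO} Conjecture 8.9.1) conjectured that
if $\G$ acts properly on a contractible manifold of dimension $d$, then
\begin{equation}\label{eqn: DO}
\bt_p(\G)=0 \qquad \textrm{for} \quad p>d/2.
\end{equation}
This is known as the \textit{action dimension conjecture}.
For free cocompact actions it is the Singer conjecture.
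In this paper we study it for projective actions on convex domains, where the quotient usually has infinite volume.

Let $V$ be a real vector space of dimension $n=d+1\geq 2$.
An open set $\Omega\subset \proj V$ is \textit{properly convex} if it is convex and bounded in some affine chart.
A discrete group $\G<{\rm PGL}(V)$ preserving $\Omega$ acts properly on this contractible $d$-manifold.
Following Danciger--Gu\'eritaud--Kassel (\cite{DGK} Definition 1.11),
an infinite discrete group $\G$ is called \textit{convex cocompact} if, for some such $\Omega$,
the convex hull in $\Omega$ of the accumulation points of all $\G$-orbits is nonempty and compact modulo $\G$.
Such a group need not be word hyperbolic, and $\Omega$ need not be homogeneous or strictly convex.

We let $\G$ act on $V$ by the lift of determinant $\pm 1$ which preserves a convex cone over $\Omega$.
Our first result concerns cohomology with finite-dimensional coefficients (see Theorem \ref{thm: twisted}).

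\begin{theorem}\label{thm: twisted intro}
Let $\G<{\rm PGL}(V)$ be convex cocompact.
If $q\leq n/2$ and $p\geq n-q$, then $H^p(\G, \bigwedge^q V^{\ast})=0$.
\end{theorem}

The bound on $p$ is sharp (\S \ref{ssec: sharp}).
Our main result is the following (\S \ref{ssec: proof main}).

\begin{theorem}\label{thm: main intro}
The vanishing \eqref{eqn: DO} holds in each of the following cases.
\begin{enumerate}
\item $\G$ is a convex cocompact subgroup of ${\rm PGL}(d+1, \R)$.
\item $\G$ is a finitely generated geometrically finite group of isometries of the real hyperbolic space $\HH^d$.
\item $d\geq 2$, and $\G$ is a word hyperbolic group with a projective Anosov representation into ${\rm PGL}(d+1, \R)$.
\end{enumerate}
\end{theorem}

All three cases come from one inequality (Theorem \ref{thm: ends}):
above the middle degree, the $L^2$-Betti numbers of a thickened convex core of finite type are bounded by those of its ends.
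Case (3) can be read as an obstruction to Anosov representations.

\begin{corollary}\label{cor: intro}
Let $\G$ be a word hyperbolic group with $\bt_p(\G)\ne 0$ for some $p\geq 2$.
Then every projective Anosov representation of $\G$ over $\R$ has dimension at least $2p+1$.
\end{corollary}

The bound of Canary--Tsouvalas (\cite{CT} Theorem 1.3) is ${\rm cd}(\G)+1$ for such a group, if it is torsion-free.
When $p={\rm cd}(\G)$, Corollary \ref{cor: intro} raises this from $p+1$ to $2p+1$.

We do not prove \eqref{eqn: DO} for geometrically infinite groups (see \S \ref{ssec: degenerate}),
nor for actions of the groups in Theorem \ref{thm: main intro} on other manifolds of smaller dimension.

The proof has three ingredients.
We cut down the cone over the thickened core by a concave function.
We then solve the equation $d\beta=\alpha$ on the smaller cone modulo $\G$ and a dilation,
using the K\"ahler identities on the tube domain over it.
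The condition $p+q\geq n$ enters twice: it gives the $L^2$-estimate,
and it makes the forms in question square integrable near the boundary.
Finally we remove the coefficients by theorems of Jaikin-Zapirain \cite{Ja} and Boschheidgen--Jaikin-Zapirain \cite{BJ}.

The earlier result closest to Theorem \ref{thm: twisted intro} is the vanishing theorem of Olbrich (\cite{Ol} Proposition 7.3)
for convex cocompact groups of isometries of $\HH^d$, and we claim no novelty for Theorem \ref{thm: twisted intro} in that case.
Olbrich uses harmonic analysis on the symmetric space, which is not available on a general convex domain.
Vanishing theorems of Kodaira--Nakano type on Hessian manifolds are due to Shima \cite{Sh} in the compact case
and to Akagawa \cite{Ak} in the complete case.
Our estimate is of the same kind.
It also uses the device of a bounded primitive of the K\"ahler form, due to Donnelly--Fefferman \cite{DF} and Gromov \cite{Gr}.
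Tamburelli \cite{Ta} used flat cohomology to determine the sign of the Euler characteristic of closed convex projective $4$-manifolds.

Among other related results, Okun--Schreve \cite{OS} showed that the Singer conjecture is equivalent to
\eqref{eqn: DO} for compact aspherical manifolds with boundary.
Their reflection construction does not preserve projective structures.
The recent preprints \cite{OA} and \cite{SV} treat the Singer conjecture in dimension four
and for subgroups of right-angled Artin groups respectively.
We use none of these results.

In \S \ref{sec: L2} we recall what we need about $L^2$-Betti numbers.
In \S \ref{sec: convex} we introduce the class of manifolds to be studied and construct the concave function.
The $L^2$-estimate is proved in \S \ref{sec: estimate}, and the vanishing with coefficients in \S \ref{sec: VT I}.
In \S \ref{sec: VT II} we deduce the results stated above.
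Examples are discussed in \S \ref{sec: example}.
Appendix \ref{sec: char} contains proofs of some standard properties of the characteristic function of a cone.

\section{$L^2$-Betti numbers}\label{sec: L2}

In this section we recall $L^2$-Betti numbers following \cite{Lu} and \cite{BJ}.

Let $\G$ be a countable group.
For a matrix $A$ over $\C\G$, we write $\rk_{\G}(A)$ for the von Neumann dimension of the closure of its image as an operator between sums of copies of $\ell^2(\G)$.
Let $Y$ be a free $\G$-CW complex of finite type, with $c_p$ orbits of $p$-cells and with boundary matrices $A_p$.
Then
\begin{equation}\label{eqn: L2 Betti}
\bt_p(Y;\G)=c_p-\rk_{\G}(A_p)-\rk_{\G}(A_{p+1}).
\end{equation}
This is a $\G$-homotopy invariant, and it equals $\bt_p(\G)$ when $Y$ is contractible.
We use the following standard facts (\cite{Lu} Chapters 1, 6 and 7).
\begin{itemize}
\item The vanishing of $\bt_p(\G)$ is unaffected by passing to a subgroup of finite index or to the quotient by a finite normal subgroup.
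\item For a subgroup $H<\G$ we have $\bt_p(\G\times_H Y;\G)=\bt_p(Y;H)$.
\item For $p\geq 2$, $\bt_p$ is additive under free products.
\item All $L^2$-Betti numbers of an infinite amenable group vanish.
\end{itemize}

Suppose now that $\G$ is finitely generated and residually finite.
Choose a decreasing sequence of normal subgroups $\G_i$ of finite index with trivial intersection.
Let $\sigma\colon \G\to {\rm GL}(k,\C)$ be any representation, not necessarily unitary.
We write $\tilde{\sigma}(A)$ for the matrix obtained from $A$ by replacing each $\gamma\in\G$ with the block $\sigma(\gamma)\gamma$.
For every matrix $A$ over $\C\G$, the following two results hold:
\begin{equation}\label{eqn: approximation}
\lim_{i\to\infty}\frac{{\rm rank}(A \textrm{ acting on copies of } \C[\G/\G_i])}{[\G:\G_i]}=\rk_{\G}(A),
\end{equation}
\begin{equation}\label{eqn: twisting}
\rk_{\G}(\tilde{\sigma}(A))=k\cdot \rk_{\G}(A).
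\end{equation}
The first is \cite{Ja} Theorem 1.3, and the second is \cite{BJ} Theorem 1.1.
Both are proved there for all sofic groups.

\begin{lemma}\label{lem: twisted approximation}
For a free $\G$-CW complex $Y$ of finite type we have
\begin{equation*}
\lim_{i\to\infty}\frac{\dim H^p(Y/\G_i, \sigma)}{[\G:\G_i]}=k\cdot \bt_p(Y;\G).
\end{equation*}
\end{lemma}

\begin{proof}
After replacing $\sigma$ with its dual, we may consider homology.
The chain complex of $Y/\G_i$ with coefficients in $\sigma$ is that of $Y/\G$ with coefficients in $\sigma\otimes \C[\G/\G_i]$.
Its $p$-th term has dimension $kc_p[\G:\G_i]$,
and its boundary maps are the matrices $\tilde{\sigma}(A_p)$ acting on copies of $\C[\G/\G_i]$.
Apply \eqref{eqn: approximation} to these matrices, and then use \eqref{eqn: twisting} and \eqref{eqn: L2 Betti}.
\end{proof}

\section{Convex projective manifolds}\label{sec: convex}

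\subsection{The characteristic function}\label{ssec: cone}

Let $\Omega\subset \proj V$ be a nonempty properly convex open set, and let $C\subset V$ be one of the two open convex cones over it.
We identify projective automorphisms of $\Omega$ with their lifts of determinant $\pm 1$ preserving $C$.
Let $C^{\ast}\subset V^{\ast}$ be the closed dual cone.
The characteristic function of $C$ (\cite{Vi}) is
\begin{equation*}
\psi(x)=\int_{C^{\ast}}e^{-\xi(x)}d\xi, \qquad x\in C.
\end{equation*}
We put $u=\psi^{-1/n}$.

Hessians will always be taken in the linear coordinates of $V$.
We say that a smooth function $f$ on $C$ is \textit{transversally concave} if it is homogeneous of degree $1$ and
$-\Hess f$ is positive semidefinite with kernel $\R x$ at every $x\in C$.
Where $f>0$, we have
\begin{equation}\label{eqn: Hess log}
\Hess(-\log f)=(d\log f)^2-f^{-1}\Hess f.
\end{equation}
The following is standard. A proof is given in Appendix \ref{sec: char}.

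\begin{lemma}\label{lem: u}
The function $u$ is transversally concave, is invariant under the automorphisms of $\Omega$, and tends to $0$ at every point of $\partial C$.
The form $\Hess(-\log u)$ is a complete Riemannian metric on $C$.
\end{lemma}

\subsection{Admissible manifolds}\label{ssec: admissible}

Convex hulls are taken in an affine chart containing $\Obar$.

\begin{definition}\label{def: admissible}
An \textit{admissible manifold} is a quotient $M=\Mt/\G$ with the following properties.
\begin{enumerate}
\item $\Mt$ is a relatively open subset of $\Obar$ containing $\Omega$.
\item $\G$ is a group of automorphisms of $\Omega$ which preserves $\Mt$ and acts on it freely and properly discontinuously.
\item No point of $\Mt-\Omega$ lies in the convex hull of $\Obar-\Mt$.
\end{enumerate}
\end{definition}

Since $\Obar$ is a closed ball, $M$ is a topological $d$-manifold with boundary.
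Its interior is $M^{\circ}=\Omega/\G$, and both $M$ and $M^{\circ}$ are classifying spaces for $\G$.
We do not assume that $M$ is compact.
Condition (3) holds in particular when the boundary is strictly convex,
that is, when every point of $\Mt-\Omega$ is an extreme point of $\Obar$.

\subsection{Cutting off the boundary}\label{ssec: cut}

The next lemma replaces a compact part of $\partial M$ by a smooth hypersurface inside $M^{\circ}$.
It plays the role of the smoothing arguments in \cite{CLT} and \cite{DGK},
but it also provides a defining function which is concave on the whole cone.

\begin{lemma}\label{lem: w}
Let $M=\Mt/\G$ be admissible and $K\subset M$ be compact.
There is a $\G$-invariant transversally concave function $w$ on $C$, positive at some point, such that
\begin{equation*}
K'=\{ \, [x]\in K\cap M^{\circ} \; | \; w(x)\geq 0 \, \}
\end{equation*}
is compact. Moreover, $dw\ne 0$ at every zero of $w$.
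\end{lemma}

\begin{proof}
Choose a compact set $\widetilde{K}\subset \Mt$ with image $K$.
The convex hull of the compact set $\Obar-\Mt$ is compact.
By Definition \ref{def: admissible} (3), a hyperplane strictly separates it from any given point of the compact set $\widetilde{K}-\Omega$.
Hence there are linear forms $h_1,\dots,h_s$ on $V$ such that the sets $\{ h_j>0 \}$ cover $\widetilde{K}-\Omega$
and each cap $\{ h_j\geq 0 \}\cap \Obar$ is a compact subset of $\Mt$.
Here signs are evaluated on $\overline{C}$.

Take a smooth convex function $\theta$ on $\R$ with $\theta(t)=0$ for $t\leq 0$ and $\theta(t)\geq t-1$ for all $t$.
We define
\begin{equation*}
F(x)=\sum_{j=1}^{s}\sum_{\gamma\in\G}u(x)\, \theta\!\left( \frac{h_j(\gamma x)}{u(x)} \right), \qquad x\in C.
\end{equation*}
A term can be nonzero only if $\gamma[x]$ lies in one of the caps.
By proper discontinuity on $\Mt$, the sum is locally finite.
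Thus $F$ is smooth, $\G$-invariant and homogeneous of degree $1$.
The tangent lines of $\theta$ have the form $t\mapsto at-b$ with $b\geq 0$.
So each term of $F$ is a supremum of convex functions $a(h_j\circ\gamma)-bu$, and $F$ is convex.

Fix $x_0\in C$ and put $w=Au-F$, where $A>0$ is so large that $w(x_0)>0$.
We have $-\Hess w\geq -A\Hess u$, and $\R x$ is in the kernel of $\Hess w$ by homogeneity.
Hence $w$ is transversally concave.
If $w(x)=0$, concavity gives $dw_x(x_0-x)\geq w(x_0)>0$.

Finally, all terms of $F$ are nonnegative, so $F\geq h_j-u$ and $w\leq (A+1)u-h_j$ for every $j$.
Since $u$ tends to $0$ at $\partial C$, the function $w$ is negative near every point of $\widetilde{K}-\Omega$.
Therefore $\widetilde{K}\cap\Omega\cap\{ w\geq 0 \}$ is closed in $\widetilde{K}$.
Its image is $K'$.
\end{proof}

\section{An $L^2$-estimate on the cone}\label{sec: estimate}

Let $M=\Mt/\G$ be admissible.
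Throughout this section we fix a function $w$ as in Lemma \ref{lem: w} and an integer $0\leq q\leq n/2$.

\subsection{The metric}\label{ssec: metric}

The set $C'=\{ x\in C \, | \, w(x)>0 \}$ is a nonempty $\G$-invariant open convex cone.
Let $M'\subset M^{\circ}$ be its image.
The inclusion $M'\subset M$ is a homotopy equivalence, because it is covered by a $\G$-equivariant map of contractible spaces.
On $C'$ we put
\begin{equation*}
\varphi=-\tfrac{1}{2}\log u-\tfrac{1}{2}\log w, \qquad g=\Hess \varphi, \qquad \rho=w/u.
\end{equation*}
By \eqref{eqn: Hess log} we have
\begin{equation}\label{eqn: g lower}
g\geq \tfrac{1}{2}\Hess(-\log u), \qquad g\geq \tfrac{1}{2}(d\log u)^2+\tfrac{1}{2}(d\log w)^2.
\end{equation}
By the first inequality and Lemma \ref{lem: u}, a path of finite $g$-length stays in a compact subset of $C$.
By the second, $\log w$ is bounded along it.
Hence $g$ is a complete metric on $C'$.
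The second inequality also shows that $d\varphi$ and $d\log\rho$ have bounded length.

Let $\delta(x)=2x$.
Since $\varphi(tx)=\varphi(x)-\log t$, the objects $g$, $d\varphi$ and $\rho$ descend to
\begin{equation*}
N=C'/(\G\times\langle\delta\rangle).
\end{equation*}
The map $x\mapsto ([x], \log u(x))$ gives a diffeomorphism
\begin{equation}\label{eqn: product}
N\simeq M'\times \R/(\log 2)\Z.
\end{equation}
Let $E_q$ be the local system on $M$ defined by the $\G$-module $\bigwedge^qV^{\ast}\otimes\C$.
We use the same symbol for its pullback to $N$, on whose fiber $\delta$ acts trivially.

\subsection{Forms on the tube domain}\label{ssec: tube}

Let $T=C'+iV$, with coordinate $z=x+iy$.
We regard $\varphi$ as a function on $T$ independent of $y$.
Then $\omega=i\partial\db\varphi$ is a K\"ahler form whose metric is a constant multiple of $g\oplus g$.
The group $\G\times\langle\delta\rangle$ acts on $T$ by complex linear isometries.

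Let $\mathcal{A}$ be the space of smooth forms $\alpha$ on $T$, of all bidegrees, which are independent of $y$ and satisfy
\begin{equation*}
\gamma^{\ast}\alpha=\alpha \quad (\gamma\in\G), \qquad \delta^{\ast}\alpha=2^q\alpha.
\end{equation*}
Let $e_J$ be the basis of $\bigwedge^qV^{\ast}$ given by the coordinates.
The assignment
\begin{equation}\label{eqn: dictionary}
\sum_{I,J}\alpha_{IJ}(x)\, dx_I\otimes e_J \; \mapsto \; \sum_{I,J}\alpha_{IJ}(x)\, d\bar{z}_I\wedge dz_J
\end{equation}
identifies $E_q$-valued $r$-forms on $N$ with forms of type $(q,r)$ in $\mathcal{A}$.
The factor $2^q$ comes from $dz_J$.
Under \eqref{eqn: dictionary}, the exterior derivative corresponds to $2\db$.

We put
\begin{equation*}
a=n-2q\geq 0, \qquad d\mu=e^{-a\varphi}\det(g)\, dx.
\end{equation*}
The measure $\mu$ is $\G$-invariant, and $\delta^{\ast}\mu=2^{a-2n+n}\mu=2^{-2q}\mu$.
So for $\alpha,\beta\in\mathcal{A}$ the measure $\langle\alpha,\beta\rangle d\mu$ descends to $N$,
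where $\langle \, , \, \rangle$ is the pointwise product defined by $\omega$.
We set
\begin{equation*}
(\alpha,\beta)=\int_N\langle\alpha,\beta\rangle\, d\mu.
\end{equation*}
Let $\mathcal{A}_c\subset\mathcal{A}$ consist of the forms whose support has compact image in $N$.

We equip the trivial line bundle on $T$ with the metric $e^{-a\varphi}$.
Its curvature form is $a\omega$.
Let $D'+\db$ be its Chern connection, $\Box'$ and $\Box''$ the Laplacians of $D'$ and $\db$,
and $\Lambda$ the adjoint of $L=\omega\wedge$.
On forms of total degree $k$, the K\"ahler identities and the Bochner--Kodaira--Nakano identity
(\cite{De} Chapters VI and VII) read
\begin{equation}\label{eqn: Kahler}
[L,\Lambda]=k-n, \qquad [\Lambda,\db]=-i(D')^{\ast}, \qquad \Box''=\Box'+a(k-n).
\end{equation}
All these operators preserve $\mathcal{A}_c$, because $\delta$ changes $\varphi$ only by a constant.

The formal adjoints on $T$ remain adjoints for the product $( \, , \, )$ on $\mathcal{A}_c$.
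Indeed, by a partition of unity on $N$, it suffices to consider forms supported over a small ball $B\subset C'$.
These can be viewed as compactly supported forms on $B\times i(V/\Z^n)$.
There the weighted volume form is a constant multiple of $d\mu\, dy$, and the usual integration by parts applies.

\subsection{The estimate}\label{ssec: estimate}

We write $\lesssim$ for an inequality up to a positive constant factor,
and put $Q(\alpha)=\|\db\alpha\|^2+\|\db^{\ast}\alpha\|^2$.

\begin{lemma}\label{lem: estimate}
For $\alpha\in\mathcal{A}_c$ of total degree $k>n$, we have $\|\alpha\|^2\lesssim Q(\alpha)$.
\end{lemma}

\begin{proof}
Since $a(k-n)\geq 0$, the third identity in \eqref{eqn: Kahler} gives
\begin{equation*}
\|(D')^{\ast}\alpha\|^2\leq (\Box'\alpha,\alpha)\leq Q(\alpha).
\end{equation*}
The second identity then gives $\|\db\Lambda\alpha\|^2\lesssim Q(\alpha)$.
We have $\omega=\db\eta$ with $\eta=-i\partial\varphi$.
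The form $\eta$ is bounded, independent of $y$, and invariant under $\G$ and $\delta$.
Using the first identity, we obtain
\begin{align*}
(k-n)\|\alpha\|^2 &\leq \|\Lambda\alpha\|^2=(\db\eta\wedge\Lambda\alpha, \alpha) \\
&=(\eta\wedge\Lambda\alpha, \db^{\ast}\alpha)+(\eta\wedge\db\Lambda\alpha, \alpha)
\lesssim \|\alpha\|\, Q(\alpha)^{1/2}. \qedhere
\end{align*}
\end{proof}

When $q=n/2$, the forms which we have to treat may just fail to be square integrable for $\mu$.
We therefore allow a small extra weight.

\begin{proposition}\label{prop: solve}
Let $r>n-q$. There is $\varepsilon>0$ such that every smooth closed $E_q$-valued $r$-form $\alpha$ on $N$ with
\begin{equation}\label{eqn: integrable}
\int_N|\alpha|^2\rho^{\varepsilon}\, d\mu<\infty
\end{equation}
is exact.
\end{proposition}

\begin{proof}
Let $\| \, \|_{\varepsilon}$, $\db^{\ast}_{\varepsilon}$ and $Q_{\varepsilon}$ be defined by the measure $\rho^{\varepsilon}\mu$,
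so that $\db^{\ast}_{\varepsilon}=\rho^{-\varepsilon}\db^{\ast}\rho^{\varepsilon}$.
Let $\beta\in\mathcal{A}_c$ be of type $(q,r)$.
Since $d\log\rho$ is bounded, Lemma \ref{lem: estimate} and the Leibniz rule give
\begin{equation*}
\|\beta\|_{\varepsilon}^2=\|\rho^{\varepsilon/2}\beta\|^2\lesssim Q(\rho^{\varepsilon/2}\beta)
\lesssim Q_{\varepsilon}(\beta)+\varepsilon^2\|\beta\|_{\varepsilon}^2,
\end{equation*}
with constants independent of $\varepsilon$.
Hence $\|\beta\|_{\varepsilon}^2\lesssim Q_{\varepsilon}(\beta)$ for small $\varepsilon>0$.

Since $(N,g)$ is complete, there are compactly supported cutoff functions exhausting $N$ whose gradients tend to $0$ uniformly.
Cutting off and mollifying, we extend the estimate to all $L^2$ forms of type $(q,r)$
in the maximal domains of $\db$ and $\db^{\ast}_{\varepsilon}$.
The usual Hilbert space argument (\cite{De} Chapter VIII, \S 1 and \S 3) now shows that
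every $\db$-closed $L^2$ form of this type is $\db$ of an $L^2$ form.
Thus $\alpha$ is exact as an $E_q$-valued current on $N$.
Currents and smooth forms compute the same cohomology, so $\alpha$ is exact.
\end{proof}

\section{Vanishing of twisted cohomology}\label{sec: VT I}

In this section we prove the general form of Theorem \ref{thm: twisted intro}.
Note that the compact set in its statement may meet $\partial M$.

\begin{theorem}\label{thm: twisted}
Let $M$ be an admissible manifold of dimension $n-1$.
Let $0\leq q\leq n/2$ and $p\geq n-q$.
If a class $c\in H^p(M,E_q)$ restricts to zero on the complement of a compact subset of $M$, then $c=0$.
\end{theorem}

If $q=0$, then $p>\dim M$ and there is nothing to prove. So we assume $q\geq 1$.

\subsection{Growth near the boundary}\label{ssec: growth}

We keep the notation of \S \ref{sec: estimate}.

\begin{lemma}\label{lem: growth}
Let $S\subset C$ be compact, and let $\alpha$ be a smooth $(p+1)$-form on $C$ with values in $\bigwedge^qV^{\ast}\otimes\C$.
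On $S\cap C'$ we have
\begin{equation*}
\det(g)\lesssim w^{-n}, \qquad |\alpha|^2\lesssim w^{p+q-1}.
\end{equation*}
\end{lemma}

\begin{proof}
Fix a Euclidean metric on $V$, and let $\lambda_1\leq\cdots\leq\lambda_n$ be the eigenvalues of $g$ at $x\in S\cap C'$.
By \eqref{eqn: Hess log},
\begin{equation*}
2g=\Hess(-\log u)+\frac{-\Hess w}{w}+\frac{(dw)^2}{w^2}.
\end{equation*}
On $S$ the function $w$ is bounded, $\Hess(-\log u)$ is uniformly positive definite,
and $-\Hess w$ is uniformly positive definite on the hyperplane $x^{\perp}$.
By the minimax principle,
\begin{equation}\label{eqn: lower}
\lambda_1\gtrsim 1, \qquad \lambda_j\gtrsim w^{-1} \quad (j\geq 2).
\end{equation}
In the other direction, $g(x,x)=1$ because $\varphi(tx)=\varphi(x)-\log t$.
We also have $g\lesssim w^{-1}$ on the kernel of $dw$, and $g\lesssim w^{-2}$ on $V$.
Hence
\begin{equation}\label{eqn: upper}
\lambda_1\lesssim 1, \qquad \lambda_j\lesssim w^{-1} \quad (j\leq n-1), \qquad \lambda_n\lesssim w^{-2}.
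\end{equation}
The bound for $\det(g)$ follows from \eqref{eqn: upper}.
The coefficients of $\alpha$ are bounded on $S$, so \eqref{eqn: lower} gives
\begin{equation*}
|\alpha|^2\lesssim(\lambda_1\cdots\lambda_{p+1})^{-1}(\lambda_1\cdots\lambda_q)^{-1}\lesssim w^{p}\cdot w^{q-1}. \qedhere
\end{equation*}
\end{proof}

\subsection{Proof of Theorem \ref{thm: twisted}}\label{ssec: proof twisted}

Suppose that $c$ vanishes outside a compact set $K_0$, and let $K$ be a compact neighborhood of $K_0$ in $M$.
Represent $c|_{M^{\circ}}$ by a smooth closed form $\alpha_1$, and write $\alpha_1=d\beta$ on $M^{\circ}-K_0$.
Let $f$ be a smooth function on $M^{\circ}$ equal to $0$ near $K_0\cap M^{\circ}$ and to $1$ outside $K$.
Then $\alpha_0=\alpha_1-d(f\beta)$ represents $c|_{M^{\circ}}$ and is supported in $K\cap M^{\circ}$.

We apply Lemma \ref{lem: w} to $K$ and use the resulting function $w$ in \S \ref{sec: estimate}.
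Pull $\alpha_0$ back to $C$ and put
\begin{equation*}
\alpha=d\log u\wedge\alpha_0.
\end{equation*}
This is a smooth closed form on $C$, which defines an $E_q$-valued form on $N$ of degree $r=p+1>n-q$.

We check \eqref{eqn: integrable}.
Since $K'$ is compact, there is a compact set $S\subset C$ such that the image of $S\cap C'$ in $N$ contains the support of $\alpha$.
On $S\cap C'$ the function $e^{-a\varphi}=(uw)^{a/2}$ is bounded, and $\rho\lesssim w$.
By Lemma \ref{lem: growth} and the inequality $p+q\geq n$,
\begin{equation*}
\int_N|\alpha|^2\rho^{\varepsilon}\, d\mu
\lesssim\int_{S\cap C'}w^{p+q-n-1+\varepsilon}\, dx
\lesssim\int_{S\cap C'}w^{-1+\varepsilon}\, dx.
\end{equation*}
The last integral is finite for every $\varepsilon>0$, because $dw\ne 0$ at the zeros of $w$.

By Proposition \ref{prop: solve}, $\alpha$ is exact on $N$.
Under \eqref{eqn: product}, its class is the product of $c|_{M'}$ with a generator of the first cohomology of the circle.
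The K\"unneth formula gives $c|_{M'}=0$.
Since $M'\subset M$ is a homotopy equivalence, $c=0$.
This proves Theorem \ref{thm: twisted}.

\section{Vanishing of $L^2$-Betti numbers}\label{sec: VT II}

\subsection{Comparison with the ends}\label{ssec: ends}

We say that a space has \textit{finite type} if it is homotopy equivalent to a CW complex with finitely many cells in each dimension.

\begin{theorem}\label{thm: ends}
Let $M=\Mt/\G$ be an admissible manifold of dimension $d$.
Let $Z\subset M$ be a subset with relatively compact complement, and $\widetilde{Z}$ its inverse image in $\Mt$.
If $M$ and $Z$ have finite type, then
\begin{equation*}
\bt_p(\G)\leq \bt_p(\widetilde{Z};\G) \qquad \textrm{for} \quad p>d/2.
\end{equation*}
In particular, \eqref{eqn: DO} holds when $M$ is compact.
\end{theorem}

\begin{proof}
Take $q=\lfloor n/2\rfloor$.
For an integer $p$, the condition $p>d/2$ is equivalent to $p\geq n-q$.
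The group $\G$ is finitely generated and linear, so it is residually finite by Malcev's theorem.
Choose subgroups $\G_i$ as in \S \ref{sec: L2}.
Each $\Mt/\G_i$ is admissible, and the complement of $\widetilde{Z}/\G_i$ in it is relatively compact.
By Theorem \ref{thm: twisted}, the restriction map
\begin{equation*}
H^p(\Mt/\G_i,E_q)\to H^p(\widetilde{Z}/\G_i,E_q)
\end{equation*}
is injective.
Divide the dimensions by $[\G:\G_i]$ and apply Lemma \ref{lem: twisted approximation} to both sides.
This gives $\binom{n}{q}\bt_p(\G)\leq\binom{n}{q}\bt_p(\widetilde{Z};\G)$.
When $M$ is compact, we take $Z=\emptyset$.
\end{proof}

\subsection{Proof of the main results}\label{ssec: proof main}

\begin{proof}[Proof of Theorem \ref{thm: twisted intro} and Theorem \ref{thm: main intro} (1)]
By \cite{DGK} \S 1, the convex cocompact subgroups of ${\rm PGL}(V)$ are the infinite holonomy groups of
compact properly convex projective orbifolds with strictly convex boundary.
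They are finitely generated, so by Selberg's lemma $\G$ has a torsion-free subgroup $\G'$ of finite index.
Then $\G'$ is the group of a compact admissible manifold.
Theorem \ref{thm: twisted} gives $H^p(\G',\bigwedge^qV^{\ast})=0$,
and restriction from $\G$ to $\G'$ is injective by the transfer.
Theorem \ref{thm: ends} gives \eqref{eqn: DO} for $\G'$, and hence for $\G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main intro} (2)]
Elementary groups are virtually abelian, so the assertion holds for them.
We may therefore assume that $\G$ is non-elementary and torsion-free.
We use the projective model of $\HH^d$.
Let $\Mt$ be the closed $1$-neighborhood in $\HH^d$ of the convex hull of the limit set, and let $\Omega$ be its interior.
Then $\Omega$ is properly convex and $\Obar-\Mt$ is the limit set.
The points of $\Mt-\Omega$ are at distance $1$ from its convex hull.
Hence $M=\Mt/\G$ is admissible.

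We use the following facts on geometrically finite groups (\cite{Bo}).
The manifold $\HH^d/\G$ has finite type.
There is a $\G$-invariant family of disjoint open horoballs centered at the parabolic fixed points,
with finitely many orbits, such that $\G$ acts cocompactly on the complement of their union in $\Mt$.
Their stabilizers are infinite, finitely generated and virtually abelian.

Let $B_1,\dots,B_s$ represent the orbits of horoballs, with stabilizers $P_1,\dots,P_s$.
We take
\begin{equation*}
Z=\bigsqcup_{j}(\Mt\cap B_j)/P_j.
\end{equation*}
Each $\Mt\cap B_j$ is nonempty and convex, so its quotient is a classifying space for $P_j$ and has finite type.
Therefore $\bt_p(\widetilde{Z};\G)=\sum_j\bt_p(P_j)=0$, and Theorem \ref{thm: ends} applies.
\end{proof}

For the last case we use the following properties of projective Anosov representations of infinite word hyperbolic groups.
\begin{itemize}
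\item[(a)] Such a representation has finite kernel and discrete image.
If its image preserves a nonempty properly convex open set, then the image is convex cocompact (\cite{DGK} Theorem 1.15).
\item[(b)] Its restriction to a quasiconvex subgroup is projective Anosov (\cite{CLS} Lemma 2.3).
\item[(c)] A non-elementary group with a projective Anosov representation into ${\rm SL}(n,\R)$
has an irreducible one of dimension at most $n$ (\cite{CT} Corollary 2.5).
\item[(d)] If the group is one-ended and is not virtually a surface group,
then the image of every irreducible projective Anosov representation preserves a nonempty properly convex open set (\cite{Zi} \S 1).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm: main intro} (3)]
Let $p>d/2$. Since $d\geq 2$, we have $p\geq 2$.
We may assume that $\G$ is infinite, and replace it by its image.
The matrices of determinant $\pm 1$ over $\G$ form a finitely generated linear group.
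Applying Selberg's lemma to it, we reduce to the case where $\G$ is a torsion-free subgroup of ${\rm SL}(n,\R)$.

By the theorems of Grushko and Stallings, $\G$ is the free product of a free group and finitely many one-ended groups $H_j$.
These factors are quasiconvex, and $\bt_p(\G)=\sum_j\bt_p(H_j)$.
If $H_j$ is virtually a surface group, then $\bt_p(H_j)=0$.
Otherwise (b), (c), (d) and (a) show that $H_j$ is isomorphic to a convex cocompact subgroup of ${\rm PGL}(d'+1,\R)$ for some $d'\leq d$.
Then $\bt_p(H_j)=0$ by case (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: intro}]
Let $n$ be the dimension of the representation.
The $L^2$-Betti numbers of a finitely generated discrete subgroup of ${\rm PGL}(2,\R)$ vanish in degrees $\geq 2$, so $n\geq 3$.
Theorem \ref{thm: main intro} (3) then gives $p\leq (n-1)/2$.
\end{proof}

\section{Examples}\label{sec: example}

In this section we examine the ranges in our theorems and the role of their hypotheses.

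\subsection{Sharpness}\label{ssec: sharp}

Let $\G<{\rm SO}(k,1)$ be the fundamental group of a closed oriented hyperbolic $k$-manifold.
We let it act on $V=\R^{k,1}\oplus\R^l$, trivially on the second summand.
This is a convex cocompact action on $\HH^{k+l}$, with $d=k+l$.

If $k=2m$, then $\bt_m(\G)\ne 0$ (\cite{Lu} Theorem 1.62).
Taking $l=0$ and $l=1$, we see that the bound in Theorem \ref{thm: main intro} is optimal for every $d\geq 2$.

If instead we take $l=q$, then $\bigwedge^qV^{\ast}$ has a trivial direct summand, so $H^k(\G,\bigwedge^qV^{\ast})\ne 0$.
Here $k=n-q-1$. Thus the bound $p\geq n-q$ in Theorem \ref{thm: twisted intro} cannot be lowered.

\subsection{Cusps}\label{ssec: cusp}

Let $\G\simeq\Z^{d-1}$ be a lattice of parabolic translations of $\HH^d$, with $d\geq 3$.
It acts unipotently on $\bigwedge^qV^{\ast}$, so the coinvariants are nonzero and $H^{d-1}(\G,\bigwedge^qV^{\ast})\ne 0$.
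Hence Theorem \ref{thm: twisted intro} fails in the presence of cusps,
and the support condition in Theorem \ref{thm: twisted} is necessary.
The contribution of the cusps disappears only in the limit over finite covers.

\subsection{The boundary of the core}\label{ssec: boundary}

Let $M$ be a compact admissible manifold.
By Poincar\'e--Lefschetz duality, Theorem \ref{thm: ends} says that
the relative $L^2$-Betti numbers of $(\Mt,\partial\Mt)$ vanish below degree $d/2$.
The long exact sequence of the pair gives
\begin{equation*}
\bt_j(\partial\Mt;\G)=\bt_j(\G) \qquad \textrm{for} \quad j<d/2-1.
\end{equation*}
This is analogous to the Lefschetz theorem for the boundary of a Stein domain.

\subsection{Degenerate ends}\label{ssec: degenerate}

Suppose that a closed hyperbolic $d$-manifold fibers over the circle with connected fiber $F$, and let $\G=\pi_1(F)$.
Then $M=\HH^d/\G\simeq F\times\R$ is admissible, with empty boundary.
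Each of its two ends carries the whole fundamental group, so Theorem \ref{thm: ends} gives no information.
Our method does not decide \eqref{eqn: DO} for such groups.

\appendix

\section{The characteristic function of a cone}\label{sec: char}

In this appendix we prove Lemma \ref{lem: u}.
A change of variables shows that $\psi$ is homogeneous of degree $-n$ and
invariant under the automorphisms of $C$ of determinant $\pm 1$.
If $x\in\partial C$, there is a nonzero $\xi_0\in C^{\ast}$ with $\xi_0(x)=0$.
The integrand defining $\psi(x)$ is then constant in the direction of $\xi_0$, so the integral diverges.
By Fatou's lemma $\psi$ tends to infinity at $x$, and $u$ tends to $0$.

Let $x\in C$ and $v\in V$.
Differentiating under the integral sign, we see that $\Hess(\log\psi)(v,v)$ is the variance of $\xi(v)$
for the probability measure $\psi(x)^{-1}e^{-\xi(x)}d\xi$ on $C^{\ast}$.
Write $\xi=t\zeta$, where $t>0$ and $\zeta$ belongs to the convex body
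\begin{equation*}
P=\{ \, \zeta\in C^{\ast} \; | \; \zeta(x)=1 \, \}
\end{equation*}
of dimension $n-1$.
Then $t$ and $\zeta$ are independent, $\zeta$ is uniformly distributed,
$\mathbb{E}(t)=n$, and $\mathbb{E}(t^2)=n(n+1)$.
With $f(\zeta)=\zeta(v)$, we obtain
\begin{equation*}
\Hess(\log\psi)(v,v)=n(n+1)\, \mathbb{E}(f^2)-n^2\, \mathbb{E}(f)^2\geq n\, \mathbb{E}(f^2).
\end{equation*}
Let $m$ be the maximum of $|f|$ on $P$, attained at $\zeta_0$.
We have $|f|\geq m/2$ on $\zeta_0+\frac{1}{4}(P-\zeta_0)$, a subset of $P$ of relative volume $4^{1-n}$.
Thus $\mathbb{E}(f^2)\geq 4^{-n}m^2$.
Since $-\log u=\frac{1}{n}\log\psi$, it follows that
\begin{equation*}
\Hess(-\log u)\geq 4^{-n}(d\log\xi)^2 \qquad \textrm{for all} \quad \xi\in C^{\ast}-\{ 0 \}.
\end{equation*}
In particular $\Hess(-\log u)$ is positive definite.
Along a path of finite length starting at $x_0$, there is $b>1$ such that
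$b^{-1}\xi(x_0)\leq\xi(x)\leq b\xi(x_0)$ for all $\xi\in C^{\ast}$.
These inequalities define a compact subset of $C$, so the metric is complete.

Finally, homogeneity of $u$ shows that $\R x$ lies in the kernel of $\Hess u$ and that $V=\R x\oplus{\rm Ker}(du)$.
By \eqref{eqn: Hess log}, $-\Hess u$ is positive definite on ${\rm Ker}(du)$.
Hence $u$ is transversally concave.

\end{document}
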